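\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rks}{\noindent{\bf Remarks.}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{Quadratic curvature decay and volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the rates of volume growth which force finite topological type on a complete manifold with nonnegative Ricci curvature and lower quadratic curvature decay. At most quadratic growth suffices, as does Euclidean growth, and in every dimension $n\geq4$ neither condition can be relaxed. In particular, a conjecture of Sha and Shen fails in dimension four, the last open case. The finiteness theorem comes from a relation between volume growth and the dimension of asymptotic cones, valid whenever the Ricci curvature is nonnegative.
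\end{abstract}

\section{Introduction}

Let $(M,m_0)$ be a pointed complete noncompact Riemannian manifold of dimension $n$. We write $r$ for the distance to $m_0$ and $V(R)$ for the volume of the ball $B(m_0,R)$. One says that $M$ has finite topological type if it is homeomorphic to the interior of a compact manifold with boundary. By a theorem of Abresch \cite{A}, this holds if the sectional curvatures satisfy $K\geq -C/r^{2+\epsilon}$. We are concerned with the scale invariant case $\epsilon=0$, where further assumptions are needed.

\begin{definition}
The manifold $M$ has lower quadratic curvature decay if $K\geq -C/r^2$ for some constant $C$. A pointed metric space has a pole at its basepoint if each of its points lies on a ray issuing from the basepoint.
\end{definition}

Our starting point is the following theorem of Yeganefar \cite[Theorem 1.2]{Y}: \emph{if $M$ has lower quadratic curvature decay and infinite topological type, then some asymptotic cone of $M$ has no pole at its basepoint.} He applied it to manifolds with $\Ric\geq0$, whose volume growth lies between linear and Euclidean, and obtained finite topological type at these two extremes. The Euclidean case is due to Sha and Shen \cite{SS}. Finiteness results for $V(R)=o(R^2)$ were known only under additional lower bounds on the volumes of unit balls \cite{SS,LS}.

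Sha and Shen conjectured that no assumption on the volume is needed when $\Ric\geq 0$. Jiang and Yang gave counterexamples in dimensions $n\geq6$ \cite{JY1} and then $n\geq5$ \cite{JY2}. As they point out in \cite{JY2}, the conjecture is true in dimension three, and dimension four remained open.

Our main result sharpens Yeganefar's theorem for manifolds with $\Ric\geq0$. The dimension of an asymptotic cone always means its rectifiable dimension, an integer whose definition is recalled in Section \ref{cones}.

\begin{theorem}\label{main}
Assume that $M$ has nonnegative Ricci curvature, lower quadratic curvature decay and infinite topological type. Then there is a sequence $R_i\to\infty$ along which $M$ has an asymptotic cone with no pole at its basepoint, whose dimension $k$ satisfies
$$2\leq k\leq n-1\qquad\text{and}\qquad \lim_{i\to\infty}\frac{V(R_i)}{R_i^k}=\infty .$$
\end{theorem}

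Under Euclidean volume growth all asymptotic cones have dimension $n$ \cite{CC2}, so this contains the theorem of Sha and Shen. At the other extreme, it replaces linear growth by quadratic growth, with no noncollapsing assumption.

\begin{cor}\label{quadratic}
If $M$ has nonnegative Ricci curvature, lower quadratic curvature decay and $V(R)=O(R^2)$, then $M$ has finite topological type.
\end{cor}

The next theorem shows that these results are optimal.

\begin{theorem}\label{examples}
Let $n\geq4$ and let $\Phi$ be any positive function tending to infinity.
\begin{enumerate}
\item For every $q\in[2,n]$ there is a complete $n$-manifold with $\Ric\geq0$, lower quadratic curvature decay and infinite second Betti number, such that
$$R^q/\Phi(R)\leq V(R)\leq R^q\,\Phi(R)\quad\text{for all large }R.$$
\item There is a complete $n$-manifold with $\Ric\geq0$, $V(R)=O(R^2)$ and infinite second Betti number, such that $K\geq-\Phi(r)/r^2$ outside a compact set.
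\end{enumerate}
\end{theorem}

\Rks
\begin{itemize}
\item[i)] The first part disproves the conjecture of Sha and Shen in dimension four. Taking $q=2$ and $q=n$, we also see that neither quadratic nor Euclidean growth can be relaxed by an unbounded factor.
\item[ii)] The second part shows that the curvature decay in Corollary \ref{quadratic} cannot be relaxed either. Jiang \cite{J} constructed examples of infinite topological type with $\Ric>0$, $K$ bounded below and almost quadratic volume growth, and asked whether quadratic growth forces finite type when $\Ric\geq0$ and $K$ is bounded below. The answer is negative.
\item[iii)] Our examples do not satisfy $K\leq C/r^2$. We leave open whether $\Ric\geq0$ and $|K|\leq C/r^2$ imply finite topological type.
\end{itemize}

Theorem \ref{main} rests on a statement in which sectional curvature plays no role.

\begin{theorem}\label{volume}
Assume that $\Ric\geq0$, and let $X$ be an asymptotic cone of $M$ along $R_i\to\infty$, of dimension $k$. Then
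$$\liminf_{i\to\infty}V(R_i)/R_i^k>0 .$$
If $X$ has no pole at its basepoint, then $V(R_i)/R_i^k\to\infty$.
\end{theorem}

\begin{cor}\label{slow}
Assume that $\Ric\geq0$.
\begin{enumerate}
\item If $V(R)=O(R^2)$, then every asymptotic cone of $M$ has a pole at its basepoint, and $\pi_1(M)$ is finitely generated.
\item If $V(R)=o(R^2)$, then either $M=\R\times N$ with $N$ compact, or the spheres $\partial B(m_0,R)$ have extrinsic diameter $o(R)$.
\end{enumerate}
\end{cor}

For linear volume growth, Corollary \ref{slow} is due to Sormani \cite{So1,So2}. The closest earlier work on Theorem \ref{volume} is that of Ye \cite{Ye}. He asked whether the order of volume growth bounds the dimension of asymptotic cones, and proved this for one cone when all of them are metric cones. He also obtained the second part of Corollary \ref{slow} under a lower bound on the volumes of unit balls. For the rectifiable dimension, Theorem \ref{volume} solves his problem and proves the conjecture stated in the introduction of \cite{Ye}, without its noncollapsing hypothesis. Corollary \ref{slow} answers the questions of Navarro, Pan and Zhu on finite generation \cite{NPZ1} and on diameter growth \cite{NPZ2} under subquadratic volume growth.

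Here is the idea behind Theorem \ref{volume}. We look at the heat kernel from $m_0$ at distance about $R$ and at time about $R$, rather than at the usual time $R^2$, and we divide it by its Gaussian factor. A weighted $L^2$ estimate shows that the result is on average at most $CV(R)^{-1/2}$. The logarithmic Sobolev inequality shows that it is on average at least $cR^{k/2}/V(R)$. Comparing the two gives $V(R)\geq cR^k$. Points which do not lie on rays produce a loss in the $L^2$ estimate, and this gives the second assertion.

Section \ref{cones} collects what we need about asymptotic cones. The heat kernel estimates are proved in Section \ref{heat} and applied in Section \ref{proofs}. Section \ref{ex}, which is independent of the others, contains the examples. In Sections \ref{cones}--\ref{proofs} we assume that $\Ric\geq0$.

\section{Asymptotic cones}\label{cones}

\subsection{Dimension and regular points}

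An asymptotic cone of $M$ along $R_i\to\infty$ is a pointed Gromov--Hausdorff limit $(X,o)$ of the spaces $(M,m_0,d/R_i)$. By Gromov's compactness theorem, the ultralimits used in \cite{Y} are of this form after passing to a subsequence. The space $X$ is proper, geodesic and noncompact. We write $|x|=d(o,x)$, and we use the following results.

\begin{itemize}
\item[(C1)] There is a unique integer $k\in[1,n]$, the \emph{dimension} of $X$, such that almost every point for the renormalized limit measure has $\R^k$ as its only tangent cone \cite{CN}. These points are called \emph{regular}. They are dense in $X$.
\item[(C2)] If $k=1$, then $X$ is isometric to a line or to a half-line \cite{KL}.
\item[(C3)] If $X$ contains a line, then it splits isometrically as $\R\times N$ \cite{CC1}.
\item[(C4)] For each $\epsilon>0$ there is $\delta=\delta(n,\epsilon)>0$ with the following property \cite{CC1}, \cite[Lemma 1.21]{ChN}. If a ball $B(x,s/\delta)\subset M$ is $\delta s$-close to a ball of the same radius in $\R^k$, then there is a harmonic map $F:B(x,s)\to\R^k$ with $|dF|\leq C(n)$ whose Gram matrix $G_{ab}=\langle\nabla F_a,\nabla F_b\rangle$ satisfies
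$$\int_{B(x,s)}\big(|G-I|+s^2|\nabla^2F|^2\big)\leq\epsilon\vol B(x,s).$$
\end{itemize}

\subsection{One-dimensional cones}

A half-line based at an interior point has no pole. The next lemma, which refines a claim in \cite[Section 3]{Ye}, allows us to disregard such cones.

For a pointed proper geodesic space $(Y,o)$, let $e_Y(s)$ be the pointed Gromov--Hausdorff distance between $([-1,1],0)$ and the closed ball of radius $s$ about $o$, rescaled to radius $1$. This is a continuous function of $s>0$. Put $\delta_0=1/100$. We first observe that, for noncompact $Y$,
\begin{equation}\label{line}
\text{if $e_Y(s)\leq\delta_0$ for all $s\geq s_0$, then $Y$ contains a line.}
\end{equation}
Indeed, choose a ray $c$ from $o$. The continuous function $g(y)=d(y,c(|y|))/|y|$ on $\{|y|\geq s_0\}$ takes only values close to $0$ or to $2$, and both kinds of values occur arbitrarily far out. So $Y$ has at least two ends, and hence a line.

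\begin{lemma}\label{dimtwo}
If some asymptotic cone of $M$ has no pole at its basepoint, then some asymptotic cone of dimension at least two has no pole at its basepoint.
\end{lemma}

\begin{proof}
By (C2), we may assume that the given cone, along $R_i$, is $([-a,\infty),0)$ with $a>0$. Then $e_M(\theta R_i)\to0$ locally uniformly in $\theta\in(0,a]$, whereas $e_M(2aR_i)>\delta_0$ for large $i$. Let $s_i$ be the largest $s\leq aR_i$ with $e_M(s)=\delta_0$. Then $s_i\to\infty$, $s_i/R_i\to0$, and $e_M\leq\delta_0$ on $[s_i,aR_i]$.

An asymptotic cone $Y$ along a subsequence of $s_i$ therefore satisfies $e_Y(1)=\delta_0$ and $e_Y(s)\leq\delta_0$ for all $s\geq1$. By \eqref{line} and (C3), $Y=\R\times N$. The factor $N$ is not a point, because $e_Y(1)>0$. It is bounded, for otherwise $Y$ would contain a flat half-plane with the basepoint on its boundary. Hence every ray of $Y$ is parallel to the factor $\R$, and $Y$ has no pole. By (C2), its dimension is at least two.
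\end{proof}

\section{Two estimates for the heat kernel}\label{heat}

Let $u_t$ be the heat kernel of $\partial_t-\Delta$ with source $m_0$, and put $f_t=-\log u_t$. We use the following estimates of Li and Yau \cite{LY}, Kotschwar \cite{Ko}, and Cheeger and Yau \cite{CY}, in which $C=C(n)$:
\begin{gather}
u_t\leq C\,V(\sqrt t)^{-1}e^{-r^2/5t},\label{LY}\\
|\nabla f_t|\leq C\,(t^{-1/2}+r/t),\label{grad}\\
u_t\geq(4\pi t)^{-n/2}e^{-r^2/4t}.\label{CY}
\end{gather}
We also use the logarithmic Sobolev inequality for the heat kernel measure \cite[Theorem 5.5.2]{BGL}: if $g$ is smooth with compact support and $\int g^2u_t=1$, then
\begin{equation}\label{LSI}
\int g^2\log (g^2)\,u_t\leq4t\int|\nabla g|^2u_t .
\end{equation}

\subsection{The upper bound}

For $t>0$ and $s\in\R$, set $\Xi(t,s)=\max_{0\leq a\leq1}(as-a^2t)$. This function is $C^1$ and nondecreasing in $s$, and it satisfies $\partial_t\Xi+(\partial_s\Xi)^2=0$. It equals $s^2/4t$ for $0\leq s\leq2t$. Define
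$$E(t)=\int_Mu_t^2\,e^{2\Xi(t,r)} .$$
The first assertion below is an instance of the integrated maximum principle of Davies and Grigor'yan \cite{D,G}.

\begin{lemma}\label{upper}
The function $E$ is finite and nonincreasing. If $b\leq r$ is a $1$-Lipschitz function which equals $r$ outside a compact set, then
$$\int_Mu_t^2\big(e^{2\Xi(t,r)}-e^{2\Xi(t,b)}\big)\leq E(t)-E(\infty).$$
\end{lemma}

\begin{proof}
Put $\xi=\Xi(t,b)$ and $E_b(t)=\int u_t^2e^{2\xi}$. We have $0\leq\xi\leq r$, and almost everywhere $|\nabla\xi|\leq1$ and $\partial_t\xi+|\nabla\xi|^2\leq0$. By \eqref{LY}, $E_b$ is finite, and the following integration by parts is justified by a cutoff:
$$E_b'=2\int(\partial_t\xi+|\nabla\xi|^2)\,u^2e^{2\xi}-2\int|\nabla(ue^\xi)|^2\leq0 .$$
The case $b=r$ is the first assertion. The difference $E(t)-E_b(t)$ is an integral over a fixed compact set, and it tends to $0$ as $t\to\infty$ by \eqref{LY}, since $M$ has infinite volume. Thus $E_b(t)\geq E_b(\infty)=E(\infty)$.
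\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lower}
Let $A,R\geq1$ and $1\leq k\leq n$. Let $\phi$ be a smooth function with $\int\phi^2=1$ and with compact support $U\subset B(m_0,AR)$. Suppose that near $U$ there are a smooth map $F$ to $\R^k$ and smooth vector fields $Y_1,\dots,Y_k$ such that $dF(Y_a)$ is the $a$-th standard basis vector, and
$$|dF|\leq A,\qquad\int|\nabla\phi|^2\leq\frac{A^2}{R^2},\qquad\sum_a\int|\dv(\phi^2Y_a)|\leq\frac AR .$$
Then, for $T=AR$,
$$\int_Uu_T^2\,e^{r^2/2T}\geq c(n,A)\,\frac{R^k}{\vol U}.$$
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $n$ and $A$. We begin with a computation familiar from the entropy formulas of Perelman and Ni (see \cite{Ni}). Let $\psi$ be smooth with compact support and $\int\psi^2=1$. Applying \eqref{LSI} to $g=\psi e^{f/2}$ gives
$$\int\psi^2(\log\psi^2+f)\leq4t\int|\nabla\psi|^2+2t\int\langle\nabla\psi^2,\nabla f\rangle+t\int\psi^2|\nabla f|^2 .$$
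Since $|\nabla f|^2=\Delta f-\partial_tf$, an integration by parts turns this into
\begin{equation}\label{entropy}
\int\psi^2\,\partial_t(tf)-t\int\langle\nabla\psi^2,\nabla f\rangle\leq-\int\psi^2\log\psi^2+4t\int|\nabla\psi|^2 .
\end{equation}

The left side is linear in $\psi^2$. We exploit this by cutting $\phi^2$ into pieces of width $\sqrt t$ in the directions of $F$. Fix $t\in(0,T]$, and for $y\in\R^k$ set
$$\Gamma(y)=(4\pi t)^{-k/2}e^{-|y|^2/4t},\qquad Z(y)=\int_M\phi^2\,\Gamma(y-F),\qquad\psi_y=\phi\sqrt{\frac{\Gamma(y-F)}{Z(y)}} .$$
Then $Z$ is a probability density on $\R^k$, and $\int\psi_y^2Z(y)\,dy=\phi^2$. With $S=-\int\phi^2\log\phi^2$, Gaussian integration gives
\begin{align*}
-\int_{\R^k}Z\int_M\psi_y^2\log\psi_y^2&=S+\frac k2\log(4\pi et)+\int_{\R^k}Z\log Z,\\
\int_{\R^k}Z\int_M|\nabla\psi_y|^2&=\int_M|\nabla\phi|^2+\frac1{8t}\int_M\phi^2|dF|^2 .
\end{align*}
Next, $(\partial_a\Gamma)(y-F)=-Y_a\big(\Gamma(y-F)\big)$, so that
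$$\partial_aZ(y)=\int_M\dv(\phi^2Y_a)\,\Gamma(y-F)\qquad\text{and}\qquad\|\nabla Z\|_{L^1}\leq A/R .$$
Jensen's inequality and the Sobolev inequality in $\R^k$ (with the $L^\infty$ norm if $k=1$) yield
$$\int Z\log Z\leq k\log\|Z\|_{L^{k/(k-1)}}\leq-k\log R+C .$$
Finally, $t\int|\nabla\phi|^2\leq C$, and by \eqref{grad}
$$t\Big|\int\langle\nabla\phi^2,\nabla f\rangle\Big|\leq t\cdot\frac{C}R\Big(\frac1{\sqrt t}+\frac{AR}t\Big)\leq C .$$
Thus, applying \eqref{entropy} to $\psi_y$ and integrating against $Z(y)\,dy$, we obtain
$$\frac d{dt}\Big(t\int\phi^2f_t\Big)\leq S+\frac k2\log t-k\log R+C\qquad(0<t\leq T).$$
By \eqref{CY}, $\limsup_{t\to0}t\int\phi^2f_t\leq\int\phi^2r^2/4$. Integrating up to $T=AR$ and dividing by $T$, we get
$$\int\phi^2\Big(f_T-\frac{r^2}{4T}\Big)\leq S-\frac k2\log R+C .$$
By Jensen's inequality,
$$\log\int_Uu_T^2e^{r^2/2T}\geq\int\phi^2\Big(-2f_T+\frac{r^2}{2T}-\log\phi^2\Big)\geq k\log R-S-C ,$$
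and $S\leq\log\vol U$. This proves the lemma.
\end{proof}

\begin{prop}\label{mass}
Let $X$ be an asymptotic cone of dimension $k$ along $R_i$, let $x\in X$ be regular, and let $x_i\in M$ converge to $x$. For every small enough $\theta>0$ there are $A,c>0$ such that, for $T_i=AR_i$ and all large $i$, we have $r\leq T_i$ on $B(x_i,\theta R_i)$ and
$$\int_{B(x_i,\theta R_i)}u_{T_i}^2\,e^{2\Xi(T_i,r)}\geq c\,\frac{R_i^k}{V(R_i)} .$$
\end{prop}

\begin{proof}
Fix a small $\epsilon=\epsilon(n)$, and write $s=\theta R_i$. If $\theta$ is small and $i$ is large, (C4) provides a map $F$ on $B=B(x_i,s)$. By the Bishop--Gromov inequality and the choice of $\epsilon$, we have $|G-I|\leq1/4$ on a subset of $B(x_i,s/2)$ of volume at least $2^{-n-1}\vol B$.

Let $\zeta$ be a smooth cutoff supported in $B$, equal to $1$ on $B(x_i,s/2)$, with $|\nabla\zeta|\leq4/s$. Let $\chi$ be a fixed smooth cutoff on the space of matrices, equal to $1$ where $|G-I|\leq1/4$ and to $0$ where $|G-I|\geq1/2$. Put
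$$\phi=\lambda\,\zeta\,\chi(G),\qquad Y_a=\sum_b(G^{-1})_{ab}\nabla F_b ,$$
where the constant $\lambda$ is chosen so that $\int\phi^2=1$. Then $\lambda^2\leq C(n)/\vol B$, and on the support of $\phi$
$$\lambda^{-1}|\nabla\phi|+\lambda^{-2}|\dv(\phi^2Y_a)|\leq C(n)\big(s^{-1}+|\nabla^2F|\big).$$
By the Hessian bound in (C4), the hypotheses of Lemma \ref{lower} hold with $R=R_i$ and with some $A>|x|+2\theta$ independent of $i$. It remains to note that $\vol B\leq V(AR_i)\leq A^nV(R_i)$.
\end{proof}

\section{Poles and finite topological type}\label{proofs}

\begin{proof}[Proof of Theorem \ref{volume}]
Proposition \ref{mass} and Lemma \ref{upper} give $cR_i^k/V(R_i)\leq E(T_i)\leq E(1)$ for large $i$. This is the first assertion.

Suppose that some $x\in X$ lies on no ray from $o$. By the Arzel\`a--Ascoli theorem, there is $\Lambda>|x|$ such that $x$ lies on no minimizing geodesic of length $\Lambda$ issuing from $o$. In other words,
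$$\Lambda-d\big(x,X\setminus B(o,\Lambda)\big)<|x| .$$
This condition on $x\in B(o,\Lambda)$ is open and excludes $o$, so we may assume that $x$ is regular. Define
$$b_i=\Lambda R_i-d\big(\cdot\,,M\setminus B(m_0,\Lambda R_i)\big)\ \text{ on }B(m_0,\Lambda R_i),\qquad b_i=r\ \text{ elsewhere}.$$
This function is $1$-Lipschitz and $b_i\leq r$. If $\theta$ is small and $i$ is large, then $r\geq\theta R_i$ and $b_i\leq r-\theta R_i$ on $B(x_i,\theta R_i)$. With $T_i=AR_i$ as in Proposition \ref{mass}, we have on this ball
$$\Xi(T_i,r)-\Xi(T_i,b_i)\geq\frac{r^2-(r-\theta R_i)^2}{4T_i}\geq\frac{\theta^2R_i}{4A},$$
which tends to infinity. Hence, by Proposition \ref{mass} and Lemma \ref{upper}, for large $i$
$$\frac c2\,\frac{R_i^k}{V(R_i)}\leq\int_Mu_{T_i}^2\big(e^{2\Xi(T_i,r)}-e^{2\Xi(T_i,b_i)}\big)\leq E(T_i)-E(\infty).$$
The right side tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{quadratic}]
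By Yeganefar's theorem and Lemma \ref{dimtwo}, some asymptotic cone of dimension $k\geq2$ has no pole at its basepoint. Along the corresponding sequence, $V(R_i)/R_i^k\to\infty$ by Theorem \ref{volume}. Bishop's inequality then forces $k<n$. Since $k\geq2$, we cannot have $V(R)=O(R^2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{slow}]
If $V(R)=O(R^2)$, then all asymptotic cones have a pole, by Lemma \ref{dimtwo} and Theorem \ref{volume}. Sormani's theorem \cite[Theorem 11]{So2} states that this implies finite generation of $\pi_1(M)$.

If $V(R)=o(R^2)$, then all the cones moreover have dimension one. So each of them is $(\R,0)$ or $([0,\infty),0)$. Since $e_M$ is continuous, only one of the two occurs. In the first case $M$ contains a line by \eqref{line}, so it splits as $\R\times N$, and $N$ must be compact. In the second case the spheres have diameter $o(R)$.
\end{proof}

\section{Examples of infinite topological type}\label{ex}

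Our manifolds are doubly warped products over a polygonal surface with infinitely many corners, each of which creates homology. A corner narrows the surface by an angle $\pi/2$, and we widen it again by letting the fibres grow. Closing off warped spheres to create homology goes back to Sha and Yang \cite{SY}. Using the concavity of a small fibre to widen a cone is an idea which also appears in \cite{JY1,JY2}.

Throughout, $p_1=1$, $p_2=n-3$ and $\{i,j\}=\{1,2\}$.

\subsection{Warped products over polygons}

By a \emph{polygon} we mean a Riemannian surface $(B,h)$, not necessarily complete, bounded by geodesic edges which are labelled $1$ or $2$. We require that $h$ extend smoothly by reflection across the edges, that it be flat near the corners, and that each corner be a right angle between edges with different labels. Let $K_h$ be the Gauss curvature and $\rho_i$ the distance to the edges labelled $i$. Given functions $f_1,f_2$, positive in the interior, consider
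$$g=h+f_1^2\,g_{S^{p_1}}+f_2^2\,g_{S^{p_2}} .$$
Suppose that $f_i=\rho_i$ near the edges labelled $i$, and that $f_i$ is smooth and even across the other edges, and positive on their interiors. Then $g$ is a smooth metric on the $n$-manifold obtained from $B\times S^{p_1}\times S^{p_2}$ by collapsing $S^{p_i}$ over the edges labelled $i$.

Put $H_i=\nabla^2f_i/f_i$ and $P=\langle\nabla f_1,\nabla f_2\rangle/f_1f_2$. The eigenvalues of the curvature operator of $g$ are $K_h$, $-P$, those of $-H_1$ and $-H_2$, and, if $p_i>1$, the number $(1-|\nabla f_i|^2)/f_i^2$. Hence, if $|\nabla f_1|,|\nabla f_2|\leq1$, we have $\Ric\geq0$ as soon as
\begin{equation}\label{A}
p_1H_1+p_2H_2\leq K_hh,\qquad\tr H_i+p_jP\leq0\quad(i=1,2).
\end{equation}

It is convenient to work first with functions which do not vanish on the boundary.

\begin{definition}
A model is a polygon with smooth functions $f_1,f_2$, positive up to the boundary and constant near the corners, which satisfy \eqref{A} and the following condition. Near each edge labelled $i$, the function $f_j$ is even and
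\begin{equation}\label{E}
K_h\geq0,\qquad p_jH_j\leq K_hh,\qquad\Delta f_j+p_i\max\big(0,\partial_{\rho_i}f_j/\rho_i\big)\leq0 .
\end{equation}
\end{definition}

These conditions are preserved when $h$, $f_1$ and $f_2$ are multiplied by three independent positive constants. They hold if $K_h\geq0$ and the $f_i$ are constant.

To pass from a model to a manifold we use a smooth minimum. Choose a smooth concave function $w$ with $w(s)=s$ for $s\leq1/2$ and $w(s)=1$ for $s\geq2$, and put $\mu(a,b)=a\,w(b/a)$. Then $\mu$ is concave, nondecreasing and homogeneous of degree one. It lies between $\frac12\min(a,b)$ and $\min(a,b)$, and it equals $\min(a,b)$ unless $1/2<b/a<2$. Also $\partial_a\mu+\partial_b\mu=w(s)+(1-s)w'(s)\leq1$, where $s=b/a$. By a \emph{profile} we mean a smooth unbounded concave function $\chi:[0,\infty)\to[0,\infty)$ with $\chi(s)=s$ near $0$.

\begin{lemma}\label{closing}
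Consider a model with $|\nabla f_i|\leq1$. Suppose that the $\epsilon$-collars of the edges are embedded, that \eqref{E} holds on them, and that they overlap only in flat neighbourhoods of the corners on which $f_1,f_2$ are constant. Let $\chi_i$ be profiles with $\chi_i(\epsilon)>2\sup_{\{\rho_i\leq\epsilon\}}f_i$. Set
$$\tilde f_i=\mu\big(f_i,\chi_i(\rho_i)\big)\ \text{ on }\{\rho_i\leq\epsilon\},\qquad\tilde f_i=f_i\ \text{ elsewhere}.$$
Then $(h,\tilde f_1,\tilde f_2)$ defines a smooth metric with $\Ric\geq0$. Its sectional curvatures over $z\in B$ are at least $-\Lambda$, provided that the model satisfies $|K_h|\leq\Lambda$, $H_i\leq\Lambda h$ and $P\leq\Lambda$ on the $\epsilon$-ball about $z$.
\end{lemma}

\begin{proof}
Smoothness and the bounds $|\nabla\tilde f_i|\leq1$ follow from the properties of $\mu$. Where two collars overlap, the $\tilde f_i$ are concave functions of two orthogonal flat coordinates, and the curvature is nonnegative.

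Consider the remaining part of a collar, labelled $1$ say, and write $\rho=\rho_1$, $\chi=\chi_1(\rho)$. By concavity and homogeneity of $\mu$, at each point there is $\vartheta\in[0,1]$ with
$$\frac{d\tilde f_1}{\tilde f_1}=\vartheta\frac{df_1}{f_1}+(1-\vartheta)\frac{d\chi}\chi,\qquad\frac{\nabla^2\tilde f_1}{\tilde f_1}\leq\vartheta\frac{\nabla^2f_1}{f_1}+(1-\vartheta)\frac{\nabla^2\chi}\chi .$$
So it suffices to check \eqref{A} and the bounds on $H_1$ and $P$ for the pair $(\chi,f_2)$.

The edge is geodesic and $K_h\geq0$, so $\nabla^2\rho\leq0$. With $\tau=\rho\chi_1'(\rho)/\chi_1(\rho)\in[0,1]$, this pair has
$$H_1\leq\tau\,\nabla^2\rho/\rho\leq0,\qquad P=\tau\,\partial_\rho\log f_2/\rho .$$
The first inequality of \eqref{A}, and the inequality $\tr H_2+p_1P\leq0$, now follow from \eqref{E}. Along the geodesics normal to the edge we have $\partial_\rho\Delta\rho\leq-K_h$ and $p_2\,\partial_\rho^2\log f_2\leq K_h$. Both $\Delta\rho$ and $\partial_\rho\log f_2$ vanish on the edge. Therefore $\Delta\rho+p_2\,\partial_\rho\log f_2\leq0$ and $\partial_\rho\log f_2\leq\Lambda\rho$. These give $\tr H_1+p_2P\leq0$ and $P\leq\Lambda$.
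\end{proof}

\subsection{Widening a sector}

We write a flat sector of angle $\alpha$, with its tip removed, as $h_0=e^{2t}(dt^2+d\theta^2)$ with $|\theta|\leq\alpha/2$. Its two sides carry labels, and $\nu$ denotes their unit normal. In the obvious orthonormal frame,
\begin{equation}\label{hess}
e^{2t}\,\nabla_0^2\psi=\begin{pmatrix}\psi_{tt}-\psi_t&\psi_{t\theta}-\psi_\theta\\ \psi_{t\theta}-\psi_\theta&\psi_{\theta\theta}+\psi_t\end{pmatrix}.
\end{equation}
Fix a smooth concave function $\sigma_0$ with $\sigma_0(s)=s$ for $s\leq0$ and $\sigma_0$ constant for $s\geq1$. Put $\sigma_c(s)=c+\sigma_0(s-c)$.

Our models will have the form
\begin{equation}\label{ansatz}
h=e^{2\gamma v}h_0,\qquad f_j=e^{\gamma\psi_j/p_j},
\end{equation}
where $\gamma>0$ is small and $v$ is even across both sides. Put $\kappa=-\Delta_0v$. Wherever $v$ is an affine function of $t$ with slope $s$, the metric $h$ is that of a flat sector of angle $(1+\gamma s)\alpha$.

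\begin{lemma}\label{perturb}
Let $Q$ be a compact part $\{t_-\leq t\leq t_+\}$ of the sector, and let $\gamma$ be small enough.
\begin{itemize}
\item[(a)] Suppose that each $\psi_j$ is locally either constant or of the form $\sigma(\Psi_j)$, where $\sigma'\geq0$, $\sigma''\leq0$ and $\Delta_0\Psi_j<0$, and where on the sides not labelled $j$ the function $\Psi_j$ is even and $\nabla_0^2\Psi_j(\nu,\nu)\leq0$. Then the last inequalities of \eqref{A} and of \eqref{E} hold on $Q$.
\item[(b)] Suppose that $\nabla_0^2(\psi_1+\psi_2)<\kappa h_0$ on $Q$, and that $\kappa>0$ and $\nabla_0^2\psi_j<\kappa h_0$ on the sides. Then the other inequalities of \eqref{A} and \eqref{E} hold on $Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (b) follows from $K_hh=\gamma\kappa h_0$ and $p_jH_j=\gamma\nabla_0^2\psi_j+O(\gamma^2)$. For (a), there is nothing to prove where $\psi_j$ is constant. Elsewhere,
\begin{align*}
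\tr H_j+p_iP&\leq\frac{\gamma\sigma'}{p_j}\big(\Delta\Psi_j+O(\gamma)\big),\\
\Delta f_j+p_i\max\Big(0,\frac{\partial_{\rho_i}f_j}{\rho_i}\Big)&\leq\frac{\gamma\sigma'f_j}{p_j}\Big(\Delta\Psi_j+p_i\max\Big(0,\frac{\partial_{\rho_i}\Psi_j}{\rho_i}\Big)+O(\gamma)\Big).
\end{align*}
Here $\Delta=e^{-2\gamma v}\Delta_0$, and $\partial_{\rho_i}\Psi_j/\rho_i$ extends continuously to the side, with value at most $O(\gamma)$. We choose first $\gamma$ and then the neighbourhood of the side.
\end{proof}

Label the sides either $(1,2)$ or $(1,1)$. A \emph{neck from $\alpha$ to $\alpha'$} is a model on a strip which, near its two ends, coincides with the small end of a flat sector of angle $\alpha$ and with the large end of a flat sector of angle $\alpha'$, the functions $f_i$ being constant near each end. After multiplication of $h,f_1,f_2$ by suitable constants, necks with matching angles can be glued one after the other.

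\begin{prop}\label{neck}
For both labellings and all $\alpha,\alpha'\in(0,\pi)$, there is a neck from $\alpha$ to $\alpha'$.
\end{prop}

\begin{proof}
If $\alpha'\leq\alpha$, take constant $f_i$ and a concave function $v$ of $t$. It is therefore enough to find, for each $\alpha\in(0,\pi)$, a neck from some angle smaller than $\alpha$ to some angle larger than $\alpha$. Indeed, the supremum of the angles which can be reached from a given one cannot then be less than $\pi$.

\emph{The functions $\psi_j$.} Choose $\omega\in(1,\pi/\alpha)$ and let $\eta(\theta)=\log\cos\omega\theta$. Then $\eta''=-\omega^2-(\eta')^2<-1$. By \eqref{hess}, the matrix $e^{2t}\nabla_0^2(t+\eta)$ has upper left entry $-1$ and determinant $\omega^2-1$, so it is negative definite.

For the labelling $(1,2)$, add a linear function to $\eta$ so that its derivative vanishes on the side not labelled $j$, and call the result $\eta_j$. By symmetry $\eta_1+\eta_2=2\eta$. After a $C^2$-small change, $\eta_j$ is even across that side, and we still have $\eta_j''<-1$ and $\nabla_0^2(2t+\eta_1+\eta_2)<0$. For the labelling $(1,1)$, take $\eta_1=\eta$ and $\psi_2=0$, and apply the following definitions only to $j=1$.

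Choose $a(t)$ with $0\leq a''\leq1$, with $a'=-1$ for $t\ll0$, and with $a(t)=t$ for $t\geq0$. Put $\Psi_j=a(t)+\eta_j(\theta)$. Then
$$e^{2t}\Delta_0\Psi_j=a''+\eta_j''<0,\qquad e^{2t}\nabla_0^2\Psi_j(\nu,\nu)=a'+\eta_j''<0 .$$
Fix $c>\max\eta_j$. For a large parameter $L$, define
$$\psi_j=\sigma_c(\Psi_j)\ \text{ for }t\leq0,\qquad\psi_j=\sigma_{c+L}(\Psi_j)\ \text{ for }t\geq0 .$$
These smooth functions satisfy hypothesis (a). There are constants $t_1>1$, $C_0$ and $\delta>0$, independent of $L$, such that:
\begin{itemize}
\item the $\psi_j$ are locally constant outside $Q=\{-t_1\leq t\leq L+t_1\}$;
\item $e^{2t}|\nabla_0^2\psi_j|\leq C_0$ everywhere;
\item $e^{2t}\nabla_0^2(\psi_1+\psi_2)\leq-3\delta h_0$ for $0\leq t\leq L$.
\end{itemize}

\emph{The function $v$.} Choose $\xi(\theta)$, even across both sides, with $\xi''\leq\delta$ everywhere and $\xi''<-C_0-\delta$ on the sides. This is possible because the negative part of $\xi''$ can be concentrated near the sides. Let $\zeta(t)\in[0,1]$ equal $1$ on $[0,L]$ and $0$ outside $[-1,L+1]$, with $\zeta''$ bounded independently of $L$. Fix $C_1>2C_0+\sup|\zeta''\xi|+\sup|\xi''|$. Set $v=U(t)+\zeta(t)\xi(\theta)$, where $-C_1\leq U''\leq\delta$ and
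\begin{gather*}
U''=\delta\ \text{ on }[1,L-1],\qquad U''=-C_1\ \text{ on }[-t_1,0]\cup[L,L+t_1],\\
U''\leq0\ \text{ outside }[0,L],\qquad U''=0\ \text{ outside }[-t_1-1,L+t_1+1].
\end{gather*}
We have $e^{2t}\kappa=-U''-\zeta''\xi-\zeta\xi''$. For $0\leq t\leq L$ this is at least $-2\delta$, and it exceeds $C_0$ on the sides. On the rest of $Q$ it exceeds $2C_0$. So (b) holds on $Q$. Outside $Q$ we have $K_h\geq0$, and the $f_j$ are locally constant. By Lemma \ref{perturb}, \eqref{ansatz} is a model for small $\gamma$.

Finally, $\int U''\geq\delta(L-2)-C_1(2t_1+4)$, which is positive if $L$ is large. Adding a linear function to $U$, we arrange that $U'(-\infty)<0<U'(+\infty)$. The angles at the two ends are $(1+\gamma U'(\mp\infty))\alpha$, as required.
\end{proof}

The next lemma serves to prescribe the volume growth. In the flat quadrant, $x_i$ denotes the distance to the side labelled $i$. The sign $\asymp$ means that the ratio of two quantities lies between two positive constants.

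\begin{lemma}\label{start}
Let $0<\beta\leq1$. There is a model on a strip, with sides labelled $(1,2)$, with the following properties. Near one end it is the small end of a flat sector of some angle $\alpha_*<\pi$, with constant $f_j$. Near the other end it is the large end of the flat quadrant, with $f_j=F_j(x_j)$, where $F_j$ is concave and $F_j(x)\asymp(1+x)^\beta$.
\end{lemma}

\begin{proof}
We use \eqref{ansatz} on the quadrant. Let $G(t)$ be nonincreasing, equal to $-t$ for $t\leq-2$ and to $0$ for $t\geq-1$. Put $\Psi_j=\log(1+x_j)+\epsilon G$. For small $\epsilon>0$ we have
$$\Delta_0\Psi_j=-(1+x_j)^{-2}+\epsilon e^{-2t}G''<0 .$$
On the side $x_i=0$, the function $\Psi_j$ is even and $\nabla_0^2\Psi_j(\nu,\nu)=\epsilon e^{-2t}G'\leq0$. Set $\psi_j=\sigma_1(\Psi_j)$ for $t\leq0$ and $\psi_j=\Psi_j$ for $t\geq0$. These functions satisfy (a), and they are constant for $t\leq-t_1$, for some $t_1>0$.

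Take $v=U(t)$ concave, affine for $t\leq-t_1-1$ and zero for $t\geq1$, with $U''=-C_1$ on $[-t_1,0]$ and $U''$ nondecreasing on $[0,1]$. If $C_1$ is large, (b) holds for $-t_1\leq t\leq0$. We apply part (a) of Lemma \ref{perturb} on $\{-t_1\leq t\leq2\}$.

For $t\geq0$, the functions $f_j=(1+x_j)^{\gamma/p_j}$ are $h_0$-concave and have orthogonal gradients. So \eqref{A} and \eqref{E} are clear for $t\geq1$. For $0\leq t\leq1$ we have $|U'|\leq|U''|$. Comparing the Hessians for $h$ and $h_0$, we find there
$$H_j\leq C\gamma^2|U''|\,h_0,\qquad\text{whereas}\qquad K_hh=\gamma e^{-2t}|U''|\,h_0 .$$
This gives the remaining inequalities for small $\gamma$. The angle $\alpha_*=(1+\gamma U'(-\infty))\pi/2$ is then less than $\pi$. To finish, we change $(1+x)^{\gamma/p_j}$ for $x\geq3$ into a concave function comparable to $(1+x)^\beta$. This affects only the flat region $t>1$, where \eqref{A} and \eqref{E} persist.
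\end{proof}

\subsection{Proof of Theorem \ref{examples}}

\emph{First part.} Put $\beta=(q-2)/(n-2)$. We begin by building a single complete model $Z$. Let $W$ be the part of the plane sector $\{0\leq\theta\leq2\pi/3\}$ on which the first Cartesian coordinate is at most $1$, with the tip removed. It begins as a sector of angle $2\pi/3$, has one right-angled corner, and ends as a sector of angle $\pi/6$. With constant $f_i$ and a change of label at the corner, it is a model. We glue the following pieces in order:
\begin{itemize}
\item a neighbourhood of the corner of the flat quadrant, with $f_1=f_2=1$;
\item a neck from $\pi/2$ to $2\pi/3$ with labels $(1,2)$, then a copy of $W$;
\item a neck from $\pi/6$ to $2\pi/3$ with labels $(1,1)$, then a copy of $W$;
\item a neck from $\pi/6$ to $\alpha_*$ with labels $(1,2)$, then the model of Lemma \ref{start} (taken with exponent $1$ if $\beta=0$).
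\end{itemize}
The corners of both copies of $W$ are placed on the side which initially has label $2$. The result $Z$ has three corners. Outside a compact set it is a flat quadrant with $f_i=F_i(x_i)$, where constant factors are absorbed into $F_i$.

Choose $\epsilon\leq1/4$ so that the $\epsilon$-collars of $Z$ are as in Lemma \ref{closing}, and so that $Z$ is flat with $f_i=1$ within distance $2\epsilon$ of its first corner. Choose $N$ larger than $\sup|\nabla f_i|$ and than $2\sup_{\{\rho_i\leq\epsilon\}}f_i$, for $i=1,2$.

We now argue by induction. Suppose that we have a complete polygon, with functions $\tilde f_i$ defining a smooth metric with $\Ric\geq0$. Suppose that the complement of a compact core is the flat quadrant minus the disc of radius $\ell$ about its corner, and that $\tilde f_i=\chi_i(x_i)$ there for some profiles $\chi_i$. To start, we take the quadrant itself, with corner $o$ and with profiles satisfying $\chi_i(x)\asymp x^\beta$ for $x\geq1$ (arbitrary profiles if $\beta=0$). For a large number $\lambda$, put
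$$a_i=\chi_i(\epsilon\lambda)/N\ \text{ if }\beta>0,\qquad a_i=3\chi_i(\ell)\ \text{ if }\beta=0 .$$
In both cases $2\chi_i(\ell)<a_i\leq\chi_i(\epsilon\lambda)/N$ for large $\lambda$.

The upper bound on $a_i$ allows us to apply Lemma \ref{closing} to $(Z,\lambda^2h,a_1f_1,a_2f_2)$, with the profiles $\chi_i$ and collars of width $\epsilon\lambda$. By the lower bound, the resulting functions equal $\chi_i(x_i)$ near the disc of radius $\ell$ about the first corner. We may therefore replace this disc by the old core. The new polygon has two more corners. It satisfies the induction hypothesis with $\ell$ a fixed multiple of $\lambda$, and with new profiles equal to $a_iF_i(x/\lambda)$ for $x\geq\epsilon\lambda$.

Repeating this step with a rapidly increasing sequence $\lambda_l$, we obtain a complete polygon $B$ and a complete manifold $M$ with $\Ric\geq0$. Let $m_0$ be the single point over $o$. The function $r$ is the pullback of the distance to $o$. By Lemma \ref{closing}, the negative curvature created at step $l$ is at least $-C/\lambda_l^2$ and lies in $\{r\leq C\lambda_l\}$, where $C$ depends only on $Z$. Thus $M$ has lower quadratic curvature decay.

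Next we estimate $V(R)$, which is a constant multiple of $\int_{B(o,R)}\tilde f_1^{\,p_1}\tilde f_2^{\,p_2}$. From now on, $C$ is independent of $l$ and of the choice of the sequence, provided it grows fast enough. Let $a_{i,l}$ be the constants used at step $l$. By their definition, $a_{i,l+1}\lambda_{l+1}^{-\beta}\asymp a_{i,l}\lambda_l^{-\beta}$, so that $C^{-l}\leq a_{i,l}\lambda_l^{-\beta}\leq C^l$. In the flat quadrant between the steps $l$ and $l+1$, and for $x_i\geq\epsilon\lambda_l$, we have
$$\tilde f_i=\mu\big(a_{i,l+1},\,a_{i,l}F_i(x_i/\lambda_l)\big).$$
It follows that, for $\lambda_l\leq R\leq\lambda_{l+1}$, the ball $B(o,R)$ has area at most $CR^2$, that $\tilde f_i\leq C^lR^\beta$ on it, and that $\tilde f_1,\tilde f_2\geq C^{-l}R^\beta$ on a subset of area at least $R^2/C$. Since $2+(p_1+p_2)\beta=q$, we get
$$C^{-l}\leq V(R)/R^q\leq C^l\qquad(\lambda_l\leq R\leq\lambda_{l+1}).$$
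It suffices to choose $\lambda_l$ so large that $\Phi\geq C^l$ on $[\lambda_l,\infty)$.

Finally, $B$ has an infinite chain of compact edges with alternating labels. Over those labelled $2$ lie embedded $2$-spheres, and over those labelled $1$ lie embedded $(n-2)$-spheres. Consecutive spheres meet transversally in one point, and the others are disjoint. Given a nontrivial finite linear combination of the $2$-spheres, consider the last one which occurs in it. The $(n-2)$-sphere which follows it has nonzero intersection number with the combination. Hence $b_2(M)=\infty$.

\medskip
\emph{Second part.} Let $\Pi\subset\R^2$ be a convex region bounded by a half-line ending at $v_1$ and by segments $[v_l,v_{l+1}]$, with exterior angle $2^{-l}$ at $v_l$ and with $|v_l|$ increasing rapidly. Label the edges alternately $1$ and $2$. Let $Z_l$ be the complete model formed by the corner of a quadrant followed by a neck from $\pi/2$ to $\pi-2^{-l}$, normalized so that $f_1=f_2=1$ at infinity.

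For large $\lambda_l$, Lemma \ref{closing} applies to $(Z_l,\lambda_l^2h,f_1,f_2)$ with the profiles $\chi_i(s)=s$. Outside a compact core, the result is a flat sector of angle $\pi-2^{-l}$ with $\tilde f_i=\mu(1,\rho_i)$. We equip $\Pi$ with the functions $\mu(1,\rho_i)$, and replace a neighbourhood of each $v_l$ by this core. This gives a complete manifold with $\Ric\geq0$, and $b_2=\infty$ as before.

There are constants $C_l$, depending only on $Z_l$, such that the $l$-th core and the neighbourhood it replaces have diameter at most $C_l\lambda_l$, and such that the part of $M$ over the core has volume at most $C_l\lambda_l^2$ and curvature at least $-C_l/\lambda_l^2$. The curvature is nonnegative elsewhere. Take $\lambda_l=|v_l|/D_l$, where $D_l$ is large in terms of $l$ and $C_l$. Then distances from the basepoint are comparable to those in $\Pi$, and the $l$-th core contributes at most $2^{-l}|v_l|^2$ to the volume. So $V(R)=O(R^2)$. Over the $l$-th core we have $K\geq-C_lD_l^2/|v_l|^2$, and this is at least $-\Phi(r)/r^2$ once $|v_l|$ is chosen large enough. \qed

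\end{document}
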